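\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{examples}[theorem]{Examples}
\newcommand{\A}{\mathbb A}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\cS}{\mathcal S}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cX}{\mathcal X}
\newcommand{\cU}{\mathcal U}
\newcommand{\cE}{\mathcal E}
\newcommand{\pz}{\pi_0^{\mathbb A^1}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}

\title{$\A^1$-connected components of smooth non-proper varieties}
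\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a smooth variety over a field of characteristic $0$, and let $\cS$ be the functor of naive $\A^1$-connected components. We prove that $X$ is $\A^1$-connected if and only if $\cS^3(X)$ is trivial, and that in this case any finite set of geometric points of $X$ lies on the image of one affine line. More generally, $\pz(X)\cong\cS^3(X)$ as sheaves whenever $X$ is log rationally connected, so Morel's conjecture holds for these varieties. On an arbitrary smooth variety, three iterations of $\cS$ compute the $\A^1$-connected component of the generic point. On the other hand, we construct a smooth affine variety on which the iterations never stabilize. This answers a question of Balwe and Gupta.
\end{abstract}
\maketitle

\section{Introduction}

Let $k$ be a field of characteristic $0$. The homotopy category $\mathcal H(k)$ of Morel and Voevodsky \cite{MV} attaches to a variety $X$ a Nisnevich sheaf $\pz(X)$, and $X$ is called $\A^1$-connected when this sheaf is trivial. The definition goes through an abstract localization, and a basic problem is to express it in terms of curves on $X$.

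A first approximation is the sheaf $\cS(X)$, obtained by identifying $\A^1$-homotopic sections of $X$ and sheafifying. Sheafification creates new homotopies, so one iterates and puts $\cL(X)=\varinjlim_n\cS^n(X)$. This sheaf is $\A^1$-invariant and receives a canonical map from $\pz(X)$ \cite{BHS}. The map is bijective on fields \cite[Theorem 1.1]{BRS}. It is an isomorphism exactly when $\pz(X)$ is $\A^1$-invariant, a property conjectured by Morel \cite{Mo} which fails for general spaces \cite{Ay}.

For proper $X$, Asok and Morel \cite{AM} showed that one iteration suffices on fields. Thus $\A^1$-connectedness of a smooth proper variety is a statement about chains of rational curves, and it implies rational connectedness. Much less is known without properness. Gupta \cite{Gu} constructed singular $\A^1$-connected varieties, of increasing dimension, which need arbitrarily many iterations. Two iterations suffice on fields for certain algebraic groups \cite{BS} and, by a theorem of Balwe and Gupta \cite{BG}, for smooth affine quadrics. The latter authors ask whether every variety $X$ admits an integer $n_X$ with $\pz(X)(K)=\cS^{n_X}(X)(K)$ for all fields $K/k$.

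In this paper we prove an analogue of the Asok--Morel theorem for all smooth varieties, and we answer this question. Two geometric notions are needed. An \emph{$\A^1$-curve} is any morphism from the affine line. A variety is \emph{log rationally connected} if two general geometric points lie on an $\A^1$-curve (see \cite{KM,CZ}). For a closed point $P$ of $\PP^1_K$, let $\cO_P$ be the \emph{completed} local ring and $K_P$ its fraction field. Borrowing a term that \cite{BG} uses for quadrics, we call $f:\PP^1_K\dashrightarrow X$ a \emph{good rational curve} if, for every $P$, the point $f\in X(K_P)$ is $\A^1$-homotopic to a point of $X(\cO_P)$. It \emph{joins} $x$ and $y$ if it is defined at $0$ and $1$ with these values.

\begin{theorem}\label{main1}
Let $X$ be a smooth log rationally connected variety over $k$.
\begin{enumerate}
\item For any field $K/k$, two points of $X(K)$ have the same image in $\pz(X)(K)$ if and only if a good rational curve over $K((\eps))$ joins them. If $K$ is large, the curve can be chosen over $K$, and $\pz(X)(K)=\cS^2(X)(K)$.
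\item The maps $\cS^3(X)\to\cL(X)\leftarrow\pz(X)$ are isomorphisms of sheaves. In particular, $\pz(X)$ is $\A^1$-invariant.
\end{enumerate}
\end{theorem}

Here $K$ is \emph{large} if every finitely generated $K$-subalgebra of $K((\eps))$ has a $K$-point. Algebraically closed fields, real closed fields and complete discretely valued fields are large \cite{Pop}. The second result shows that the hypothesis of Theorem \ref{main1} is homotopical.

\begin{theorem}\label{main2}
Let $X$ be a smooth variety over $k$.
\begin{enumerate}
\item The following are equivalent, where $\Omega$ runs over the algebraically closed extensions of $k$:
\begin{enumerate}
\item $\pz(X)(\Omega)=*$ for all $\Omega$;
\item $X$ is log rationally connected;
\item for all $\Omega$, every finite subset of $X(\Omega)$ lies on one $\A^1$-curve.
\end{enumerate}
\item $X$ is $\A^1$-connected if and only if $\cS^3(X)=*$.
\end{enumerate}
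\end{theorem}

The closest earlier result to (1) that we know for non-proper varieties is due to Choudhury and Roy \cite{CR}. They deduce the existence of $\A^1$-curves from $\A^1$-connectedness, and conclude that an $\A^1$-connected smooth affine complex surface has negative logarithmic Kodaira dimension.

The question of Balwe and Gupta has a positive answer generically, and a negative answer in general.

\begin{theorem}\label{main3}
\leavevmode
\begin{enumerate}
\item Let $X$ be a smooth variety over $k$, and let $x,y\in X(K)$ with $x:\Spec K\to X$ dominant. If $x$ and $y$ agree in $\pz(X)(K)$, then they agree in $\cS^3(X)(K)$. If moreover $K$ is algebraically closed, they lie on one $\A^1$-curve.
\item There is a complement $X$ of a hypersurface in an affine space over $\mathbb Q$ such that, for every field $K$ of characteristic $0$ and every $n\geq1$, the map $\cS^n(X)(K)\to\cS^{n+1}(X)(K)$ is not injective.
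\end{enumerate}
\end{theorem}

Taking for $k$ a countable field of definition, we see that (1) applies to very general points of a complex variety. The exponent $2$ for large fields is optimal, as the real sphere shows \cite{BG}. We do not know whether the exponent $3$ can be lowered to $2$ over other fields, as it can for quadrics.

Section \ref{geometry} uses complex analysis to construct $\A^1$-curves, and shows that every smooth variety, after blowing up, has a fibration with log rationally connected generic fibre which no homotopy can leave. Section \ref{patching} proves Theorem \ref{main1} by patching a homotopy into each pole of a rational curve. The last two sections prove Theorems \ref{main3} and \ref{main2}.

\section{Preliminaries}

All fields have characteristic $0$. Varieties are separated, geometrically integral and of finite type. We use Hironaka's resolution theorems freely. By \emph{approximation} we mean the theorem of Artin and Popescu \cite{Po}: over an excellent henselian local ring, a solution of a system of polynomial equations in the completion can be approximated to any order by solutions in the ring.

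\subsection{Preliminaries on $\A^1$-connected components}

Sheaves on $Sm/k$ are evaluated on filtered colimits of smooth $k$-algebras, in particular on all fields $K/k$, by passing to the colimit. For a separated $k$-scheme $X$ of finite type, write $x\sim_n y$ if $x,y\in X(K)$ agree in $\cS^n(X)(K)$. Thus $\sim_0$ is equality and $\cS^n(X)(K)=X(K)/{\sim_n}$. The map $X\to\pz(X)$ is an epimorphism \cite{MV}. By \cite[Theorem 1.1]{BRS}, $x$ and $y$ agree in $\pz(X)(K)$ if and only if $x\sim_ny$ for some $n$.

We use the ghost homotopies of \cite{BHS} in the following form.

\begin{definition}
An \emph{$n$-ghost homotopy} over $K$ consists of $f\in X(K(t))$ and points $a_P\in X(\cO_P)$, one for each closed point $P\in\A^1_K$, such that $a_P\sim_nf$ in $X(K_P)$ for all $P$ and $a_P=f$ for almost all $P$. Its \emph{endpoints} are $a_0(0)$ and $a_1(1)$.
\end{definition}

\begin{lemma}\label{ghost}
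The relation $\sim_{n+1}$ on $X(K)$ is generated by the pairs of endpoints of $n$-ghost homotopies. In particular, the relations $\sim_n$ depend only on $X_K$.
\end{lemma}

\begin{proof}
The relation is generated by the pairs $(H(0),H(1))$ with $H\in\cS^n(X)(\A^1_K)$. Such an $H$ lifts to $X$ on a dense open set and on the henselization at each remaining point. This gives a ghost homotopy.

Conversely, let $(f,(a_P))$ be given. The relation $a_P\sim_nf$ means that $(a_P,f)$ factors through a morphism $T\to X\times X$, with $T$ smooth and affine, whose two components agree in $\cS^n(X)(T)$. By approximation we may assume, without changing $a_P(P)$, that $a_P$ and this factorization are defined over the henselization and its fraction field. Then $a_P$ extends to a Nisnevich neighbourhood $V$ of $P$ and agrees with $f$ in $\cS^n(X)(V\setminus P)$. Gluing at the finitely many $P$ with $a_P\neq f$ gives $H$.
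\end{proof}

\begin{lemma}\label{modify}
Let $X$ be a smooth variety, and let $X'\to X$ be a blow-up with smooth centre or a torsor under a vector bundle. Then $X'(K)/{\sim_n}\to X(K)/{\sim_n}$ is bijective for $n\geq1$. Moreover, $X'$ is log rationally connected if and only if $X$ is.
\end{lemma}

\begin{proof}
Points of $X$ with values in a field, in a discrete valuation ring or in $K[t]$ lift to $X'$. Two $K$-points of a fibre are $\A^1$-homotopic. This proves the case $n=1$. By induction, any lift of an $n$-ghost homotopy with $n\geq 1$ is an $n$-ghost homotopy, provided we lift $f$ and almost all $a_P$ in the same way. Finally, an $\A^1$-curve through a generic pair of points lifts through any lift of the pair.
\end{proof}

By Chow's lemma and resolution, a sequence of such blow-ups makes $X$ quasi-projective. By the theorem of Jouanolou and Thomason \cite[Proposition 4.4]{We}, there is such a torsor with $X'$ affine.

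\subsection{Preliminaries on $\A^1$-curves}

A \emph{family} of $\A^1$-curves is a morphism $h:M\times\A^1\to X$ with $M$ smooth and quasi-projective. We write $h_s=h(\cdot,s)$. The family is \emph{very free} if the three maps
\[
(h,pr_2):M\times\A^1\to X\times\A^1,\quad (h_0,h_1):M\to X\times X,\quad \partial_sh(\cdot,0):M\to T_X
\]
are smooth. The next lemma is standard; see \cite[\S5]{KM} and \cite[\S2]{CZ}.

\begin{lemma}\label{veryfree}
Let $X$ be smooth and quasi-projective over an algebraically closed field. Let $h$ be a family with $M$ irreducible, $h_0$ constant and $h_1$ dominant. Then a general member of $h$ belongs to a very free family.
\end{lemma}

\begin{proof}
Choose a compactification $\bar X$ with simple normal crossings boundary $D$, and extend a general member to $g:\PP^1\to\bar X$. Its deformations with fixed contact orders at $\infty$ are governed by $\cE=g^*T_{\bar X}(-\log D)$. By generic smoothness, the sections of $\cE$ vanishing at $0$ generate the fibre at $1$. So $\cE$ is ample and $H^1(\cE(-2))=0$. Hence the deformation space is smooth, and so is evaluation on any subscheme of $\A^1$ of length at most $2$.
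\end{proof}

Over $\C$, all $\A^1$-curves on $X$ occur in countably many families. We will combine this with Baire's theorem.

\subsection{Preliminaries on holomorphic families}

Let $B$ denote an open ball with centre $0$ in some $\C^l$, with coordinate $\lambda$. A holomorphic map $w$ from $\{|t|>r\}\times B$ to a quasi-projective variety is \emph{meromorphic at infinity} if it extends meromorphically across $\{\infty\}\times B$ as a map to projective space. Composition with algebraic morphisms preserves this property. If such a $w$ is holomorphic on $\C\times B$, then each $w(\cdot,\lambda)$ is an $\A^1$-curve.

\begin{lemma}\label{branches}
Let $w$ be meromorphic at infinity, let $U$ be an affine open set meeting its image, and let $U'\to U$ be finite \'etale. Replace $B$ by a small ball about a general point, increase $r$, and substitute $t=c+\tau^e$, with $c$ arbitrary and $e$ sufficiently divisible. Then $w$ takes values in $U$, and all its lifts to $U'$ are single-valued and meromorphic at infinity.
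\end{lemma}

\begin{proof}
The locus where $w\notin U$ lies in an analytic hypersurface which extends across $\{\infty\}\times B$. Near a general point of $\{\infty\}\times B$ this locus is empty. There $U'$ pulls back to a finite covering of a punctured disc times a ball, which the substitution trivializes. The coordinates of a lift satisfy monic equations with meromorphic coefficients, so they are meromorphic.
\end{proof}

The following is a form of the gluing lemma for sprays in Oka theory \cite[Chapter 5]{Fo}.

\begin{lemma}\label{cousin}
Let $\cX\to\C$ be a holomorphic submersion. Let $\gamma$ be a smooth Jordan curve with interior $D_-$ and exterior $D_+\ni\infty$. Let $F$ and $F_N$, $N\geq 1$, be holomorphic families of sections over a neighbourhood of $\gamma$, parametrized by $B$. Suppose that $F_N\to F$ locally uniformly, and that $\partial_\lambda F(t,0)$ maps onto the vertical tangent space for $t\in\gamma$.

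Then there are a smaller ball $B'$ and, for large $N$, continuous maps $\alpha_N^\pm:\overline D_\pm\times B'\to B$, holomorphic on $D_\pm\times B'$ and converging uniformly to $(t,\lambda)\mapsto\lambda$, such that
\[
F(t,\alpha_N^-(t,\lambda))=F_N(t,\alpha_N^+(t,\lambda))\qquad(t\in\gamma).
\]
If the $F_N$ depend holomorphically on further parameters and converge uniformly in them, the same is true of the $\alpha_N^\pm$.
\end{lemma}

\begin{proof}
On an annulus around $\gamma$, the kernel of $\partial_\lambda F(t,0)$ has a holomorphic complement. The inverse function theorem along this complement gives, after shrinking, holomorphic maps $\delta_N\to0$ with $F_N(t,\lambda)=F(t,\lambda+\delta_N(t,\lambda))$. The Cauchy integral gives bounded operators $\Pi_\pm$ on the H\"older space $C^{1/2}(\gamma,\C^l)$ such that $\Pi_--\Pi_+=\mathrm{id}$ and $\Pi_\pm\beta$ extends holomorphically to $D_\pm$. The derivatives of $\delta_N$ also tend to $0$. So for large $N$ the contraction principle solves
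\[
\beta=\Pi_+\delta_N(\cdot,\lambda+\beta),
\]
with $\beta\to0$ holomorphic in all parameters. Take $\alpha_N^\pm=\lambda+\Pi_\pm\delta_N(\cdot,\lambda+\beta)$.
\end{proof}

If $F$ extends over $D_-$ and $F_N$ over $D_+\setminus\{\infty\}$, the two sides of the identity glue holomorphically across $\gamma$, by Morera's theorem. If $F_N$ is meromorphic at infinity, so is the glued family.

\section{$\A^1$-curves in fibrations}\label{geometry}

\subsection{Horizontal curves}

The following plays the role that the theorem of Graber, Harris and Starr \cite{GHS} plays for proper varieties.

\begin{proposition}\label{horizontal}
Let $p:\cX\to\A^1$ be a smooth surjective morphism from a quasi-projective variety over an algebraically closed field. Suppose that the generic fibre is a log rationally connected variety. Then there is a dominant family of $\A^1$-curves in $\cX$ whose members are not contracted by $p$.
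\end{proposition}

By spreading out we may work over $\C$, and we may assume that the relative dimension $d$ is positive. We are free to make base changes $t=c+\tau^e$. The proof has three steps.
\begin{itemize}
\item[(i)] We construct a $C^\infty$ section which is algebraic near $\infty$.
\item[(ii)] We perturb it so that it is holomorphic outside finitely many discs, and on each disc fails to be holomorphic only along a family of $\A^1$-curves.
\item[(iii)] We remove the discs by Runge's theorem, placing every pole at $\infty$.
\end{itemize}
Step (ii) is a variant of the grafting method of Donaldson \cite{Do} and Gournay \cite{Go}; see \cite{DGX} for approximation theorems for projective rationally connected fibrations. The argument with fundamental groups in (i) is in the spirit of \cite{Ko3}.

\begin{proof}
By Lemma \ref{veryfree} the geometric generic fibre has a very free family. Spread it out to an irreducible family $h:M\times\A^1\to\cX$ of vertical curves, with $M\to\cX\times_{\A^1}\cX$ and $M\to T_{\cX/\A^1}$ smooth. Choose $m_1,\dots,m_d\in M$ over a basis $e_1,\dots,e_d$ of one vertical tangent space. Through $m_i$ choose a smooth $d$-dimensional subvariety $Z_i$ whose tangent space is mapped by $h_0$ onto a complement of $e_i$. Put $Z=\coprod Z_i$. The map $Z\times\A^1\to\cX$ is \'etale at the points $(m_i,0)$. Hence there is a dense affine open set $\cU\subset\cX$ with the following property:
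\begin{quote}
$h:Z\times\A^1\to\cX$ is finite \'etale over $\cU$, and at each point of $\cU$ the vectors $h_*\partial_s$ coming from its preimages span the vertical tangent space.
\end{quote}
By generic topological triviality, $\cU$ is a fibre bundle with connected fibres over the complement of a finite set $\Sigma\subset\C$. We may assume that $0\notin\Sigma$.

\medskip\noindent\textbf{Step 1: a $C^\infty$ section.}
Keeping $Z$ fixed, shrink $M$ so that it lies over $\C\setminus\Sigma$, the maps $h_0,h_1$ take values in $\cU$, and $W=h^{-1}(\cU)\subset M\times\A^1$ is a fibre bundle over $M$.

For $m\in M$ over $t$, the image of $\pi_1(W_m)\to\pi_1(\cU_t)$ has finite index. Indeed, let $M'$ be the component through $m$ of the fibre of $h_0$. Then $W|_{M'}\to\cU_t$ is a dominant morphism of smooth varieties, so its image on $\pi_1$ has finite index. The group $\pi_1(W|_{M'})$ is generated by $\pi_1(W_m)$ and by loops in $M'\times\{0\}$, and the latter set is contracted.

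After a base change $t=\tau^e$, there is an algebraic section $m(t)$ of $M$, holomorphic on a neighbourhood of $\{r\leq|t|<\infty\}$. Here we take $r$ large enough that $\Sigma\subset\{|t|<r\}$. Near each point of $\Sigma$ choose a holomorphic section of $p$ which lies in $\cU$ away from that point. Let $A$ be the disc $\{|t|\leq r\}$ with small open discs about $\Sigma$ removed. It retracts onto a graph containing the small circles, and the fibres of $\cU$ are connected. So the local sections extend to a continuous section $u$ over $\{|t|\leq r\}$ with $u(A)\subset\cU$.

Let $S$ be the circle $|t|=r$. The image of $\pi_1(m^*W|_S)\to\pi_1(\cU|_S)$ has finite index, so it contains a positive power of the class of $u|_S$. After a further base change $t=\tau^e$, the section $u|_S$ is therefore homotopic, through sections of $\cU$, to $h(m(t),\sigma(t))$ for a continuous function $\sigma$ on $S$. We may take $\sigma$ to be a Laurent polynomial. Insert the homotopy in a collar, define $u=h(m,\sigma)$ outside, and smooth the result.

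We obtain a $C^\infty$ section $u$ over $\C$, algebraic near $\infty$, such that $u(A)\subset\cU$ and $\bar\partial u$ is supported in the interior of the connected region $A$.

\medskip\noindent\textbf{Step 2: concentrating $\bar\partial u$ on discs.}
Take a smooth projective model of $\cX$ over $\PP^1$. Blow up points over $\infty$ until $u$ misses the closure of the boundary over $\A^1$, and delete this closure and the critical locus. This gives a smooth morphism $\cX^+\to\PP^1$ extending $p$, of which $u$ is a section. Put $\mathcal N=u^*T_{\cX^+/\PP^1}$. Averaging fibre coordinates with a partition of unity on $\PP^1$ identifies a neighbourhood of $u(\PP^1)$ with a neighbourhood of the zero section of $\mathcal N$, smoothly and fibrewise holomorphically. So sections $w$ near $u$ correspond to small sections $\xi$ of $\mathcal N$.

Cover the support of $\bar\partial u$ by a non-empty finite collection of discs, with closures in the interior of $A$. Let $i$ run over the pairs consisting of one such disc $O_i$ and a local inverse $\nu_i$ of $Z\times\A^1\to\cX$ near $u(\overline{O_i})$. Let $v_i$ be the holomorphic vector field $h_*\partial_s\circ\nu_i$. Then $\bar\partial u=\sum_ic_iv_i(u)$ for smooth $(0,1)$-forms $c_i$ supported in $O_i$. Consider the equation
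\begin{equation}\label{CR}
\bar\partial w=\sum_i\phi_i\cdot\Big(c_i+\sum_{j=1}^J\mu_jc_{ij}\Big)v_i(w)
\end{equation}
for $y=(\xi,\mu)$, where the $\phi_i$ are bounded functions and the $c_{ij}$ are smooth $(0,1)$-forms supported in $O_i$.

If all $\phi_i=1$, then $y=0$ is a solution. The linearization there is
\[
L:W^{1,4}\oplus\C^J\to L^4,\qquad L(\xi,\mu)=D\xi-\sum_{i,j}\mu_jc_{ij}v_i(u),
\]
where $D$ is a complex linear Cauchy--Riemann operator on $\mathcal N$, independent of the $c_{ij}$. Fix $t_*\in\C\setminus A$. By Serre duality, the cokernel of $D$ on $\{\xi(t_*)=0\}$ is dual to a finite-dimensional space of meromorphic forms. No non-zero such form vanishes on a disc. Hence we can choose the $c_{ij}$ so that $L$ is surjective on $\{\xi(t_*)=0\}$. Then $\ker L\to\mathcal N_{t_*}$ is surjective. Let $T$ be a bounded right inverse of $L$. It is compact as an operator into $\mathcal B=C^0(\mathcal N)\oplus\C^J$.

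Equation \eqref{CR} has the form
\[
Ly=Q_\phi(y):=Q(t,y)+\sum_i(\phi_i-1)G_i(t,y),
\]
where $Q$ and $G_i$ are smooth in $t$ and holomorphic in $(\xi(t),\mu)$, and $Q$ vanishes to second order at $y=0$.

Choose disjoint closed discs in the open unit square, one for each $i$. Let $\chi_i$ be the $\mathbb Z^2$-periodic function of mean $1$ given by a multiple of the indicator function of the $i$-th disc. Put $\phi_i^N(t)=\chi_i(Nt)$. These functions are uniformly bounded and tend weakly to $1$. So $(Q_{\phi^N}-Q)(y_N)\to0$ weakly in $L^4$ whenever $y_N$ converges in a small ball of $\mathcal B$.

Now let $\mathcal B'=C^{1/4}(\mathcal N)\oplus\C^J$. Its bounded sets are relatively compact in $\mathcal B$, and $T$ is still compact as an operator into $\mathcal B'$. It follows that $TQ_{\phi^N}\to TQ$ uniformly on a small ball of $\mathcal B'$. These maps are holomorphic, so their derivatives converge on a smaller ball. For large $N$ the contraction principle therefore solves
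\[
y=\lambda+TQ_{\phi^N}(y),
\]
holomorphically in $\lambda$, for $\lambda$ in a fixed small ball $B\subset\ker L$. The solutions converge uniformly to that of $y=\lambda+TQ(y)$, which is $\lambda+O(|\lambda|^2)$. For large $N$, the resulting sections $w(t,\lambda)$ thus have $\partial_\lambda w(t_*,0)$ surjective and satisfy $w(A\times B)\subset\cU$.

Fix a large $N$. Call a disc in the support of $\phi_i^N$ a \emph{hole} if it meets the support of $c_i$ or of some $c_{ij}$. The holes are disjoint, and each lies in its $O_i$. Away from them $w$ is holomorphic. Near a hole, $\bar\partial w$ is a multiple of $v_i(w)$, so the $Z$-component of $\nu_i\circ w$ is holomorphic. Choose a Jordan domain $\Delta$ in the interior of $A$ containing all the holes. We have a continuous family of sections $w:\C\times B\to\cX$, holomorphic in $\lambda$, and finitely many disjoint closed Jordan domains in $\Delta$, the holes, such that:
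\begin{enumerate}
\item[(a)] $w$ is holomorphic off the holes and meromorphic at infinity, and $\partial_\lambda w$ is surjective somewhere off the holes;
\item[(b)] $w(\overline\Delta\times B)\subset\cU$;
\item[(c)] to each hole is assigned one of the continuous lifts $(z,\sigma):\Delta\times B\to Z\times\A^1$ of $w$, and $z$ is holomorphic near that hole.
\end{enumerate}

\medskip\noindent\textbf{Step 3: removing the holes.}
Given a family satisfying (a)--(c) with at least one hole, we construct another in which fewer distinct lifts are assigned.

Apply Lemma \ref{branches} with $c\in\Delta$ outside the holes. The preimage of $\Delta$ is again a Jordan domain, and the lifts over it are the pull-backs of those over $\Delta$. So (a)--(c) persist with the same number of assigned lifts. Now all lifts of $w$ over $\{|t|\geq r\}$, for some large $r$, are single-valued and meromorphic at infinity. The centre of $B$ is general. Hence, off the holes and a discrete set, $w(t,0)\in\cU$ and $\partial_\lambda w(t,0)$ is surjective.

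Fix an assigned lift $(z,\sigma)$. Choose Jordan domains $\Delta',\Delta''$ with disjoint closures in $\Delta$, so that $\Delta''$ contains the holes assigned this lift and $\Delta'$ contains the others. Join $\overline{\Delta''}$ to the circle $|t|=r$ by a simple arc which avoids $\overline{\Delta'}$ and the discrete set. After shrinking $B$, the lift extends to a neighbourhood of
\[
\overline{\Delta''}\cup\text{arc}\cup\{|t|\geq r\},
\]
and $z$ is holomorphic throughout this neighbourhood. In it choose a smooth Jordan curve $\gamma$, avoiding the discrete set, whose exterior $D_+$ is a thin neighbourhood of the displayed set and $\infty$. Thus $\overline{\Delta'}\subset D_-$.

The function $\sigma$ is holomorphic near $\gamma\times B$. By Taylor expansion in $\lambda$ and Runge's theorem, it is there a locally uniform limit of polynomials $\sigma_N$ in $\lambda$, $t$ and $(t-t_1)^{-1}$, where $t_1\in\Delta'$. Put $F_N=h(z,\sigma_N)$. This family is holomorphic near $\overline D_+\setminus\{\infty\}$ and meromorphic at infinity, and $F_N\to w$ near $\gamma$. Glue it to $w|_{D_-}$ by Lemma \ref{cousin}. On $D_-$ the new family is $w(t,\alpha_N^-(t,\lambda))$. For large $N$ it satisfies (a)--(c) for $\Delta'$ and the holes in $\Delta'$, and it uses one lift fewer.

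By induction we reach a family without holes. Its members give $\A^1$-curves in the original $\cX$ lying over a non-constant polynomial, and by (a) they cover a non-empty open set. By Baire's theorem, some algebraic family of such curves is dominant.
\end{proof}

\begin{corollary}\label{everypoint}
Let $X$ be a smooth quasi-projective log rationally connected variety over an algebraically closed field. Any closed points $x_1,\dots,x_r$ lie on one $\A^1$-curve. Every closed point is in the image of $h_0$ for some very free family $h$.
\end{corollary}

\begin{proof}
Blow up $X\times\A^1$ at the points $(x_i,i)$ and remove the strict transforms of the fibres $X\times\{i\}$. The result satisfies the hypotheses of Proposition \ref{horizontal}, and its fibre over $i$ maps to $x_i$. We obtain a dominant family of $\A^1$-curves in $X$, each passing through all the $x_i$. Reparametrizing its members by affine maps gives a family with $h_0=x_1$ and $h_1$ dominant. Now apply Lemma \ref{veryfree}.
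\end{proof}

\subsection{The quotient by $\A^1$-curves}

The next construction is modelled on the rational quotient of Campana and Koll\'ar--Miyaoka--Mori \cite[Chapter IV]{Ko1}. The additional point is that two $\A^1$-curves must be merged into a curve with only one pole.

\begin{proposition}\label{quotient}
Let $X$ be a smooth variety over $k$. There are a sequence of blow-ups with smooth centres $X'\to X$, with $X'$ quasi-projective, and a dominant morphism of varieties $\rho:X'\to Y$ such that:
\begin{enumerate}
\item the generic fibre of $\rho$ is a log rationally connected variety;
\item for every field $K/k$, every dominant morphism $\A^1_K\to X'$ is contracted by $\rho$.
\end{enumerate}
\end{proposition}

\begin{proof}
We may assume that $X$ is quasi-projective and that $k\subset\C$ is finitely generated. We first work over $\C$. For an irreducible family $h$, let $\Gamma(h)\subset X\times X$ be the closure of the set of pairs $(h(m,0),h(m,s))$. Call $h$ \emph{covering} if $h_0$ is smooth. The constant curves form a covering family. Choose a covering family $h$ for which $\Gamma=\Gamma(h)$ has maximal dimension.

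\medskip\noindent\textbf{Claim:} If $h':M'\times\A^1\to X$ is covering and $h(m,t)=h'(m',0)$, then $(h(m,0),h'(m',s))\in\Gamma$ for all $s$.

\begin{proof}[Proof of Claim]
The triples $(m,t,m')$ in question form a scheme smooth over $M\times\A^1$. So each lies on an irreducible subvariety $W$ which is \'etale over $M\times\A^1$. Define $\Psi:W\times\A^1\to X\times X$ by $\Psi(m,t,m',s)=(h(m,0),h'(m',s))$. The closure of its image is irreducible and contains $\Gamma$. It suffices to show that $\Psi$ has rank at most $\dim\Gamma$.

By Lemma \ref{branches}, for a suitable ball $B\subset M$ and $t=\tau^e$, the variety $W$ has a branch $m'(\tau,\lambda)$ over $\{|\tau|>r\}\times B$ which is meromorphic at infinity. Put $F(\tau,\lambda)=h(\lambda,\tau^e)$. The derivative $\partial_\lambda F(\tau,0)$ is surjective at $\tau=0$, hence on some circle $\gamma$ of radius greater than $r$. Let $(\tau_1,s)$ vary in a small ball, with $\tau_1$ outside $\gamma$ and bounded away from it, and put
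\[
F_N(\tau,\lambda)=h'\big(m'(\tau,\lambda),\,s(\tau/\tau_1)^N\big).
\]
Then $F_N\to F$ near $\gamma$. Lemma \ref{cousin} yields $\A^1$-curves $g_N$, holomorphic in $(\lambda,\tau_1,s)$, for which $\Psi_N=(g_N(0),g_N(\tau_1))$ converges to $\Psi$. For large $N$, the generic rank of $\Psi_N$ is at least that of $\Psi$, and its first component is somewhere a submersion. By Baire's theorem and the identity theorem, the image of $\Psi_N$ lies in a single $\Gamma(h'')$. Then $h''_0$ is dominant, so $h''$ is covering after shrinking its base. The maximality of $\dim\Gamma$ gives the bound.
\end{proof}

Taking $t=0$ shows that $\Gamma(h')\subset\Gamma$ for every covering $h'$. So $\Gamma$ is invariant under $\operatorname{Aut}(\C/k)$ and is defined over $k$. Any irreducible dominant family becomes covering after adding a translation parameter and shrinking. Doing this to $h$ shows that $\Gamma$ is symmetric.

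The Claim with $h'=h$ gives $\Gamma_y\subset\Gamma_x$ for general $(x,y)\in\Gamma$, and symmetry gives equality. On a dense open set $X^\circ$, let $\rho$ send $x$ to the Hilbert point of the closure of $\Gamma_x$ in a projective closure of $X$. Let $Y$ be the closure of the image. Since $y\in\Gamma_y$ for all $y$, the underlying set of $X^\circ\times_YX^\circ$ is $\Gamma\cap(X^\circ\times X^\circ)$. This is irreducible, so the generic fibre of $\rho$ is geometrically irreducible.

Resolve the indeterminacy of $\rho$ to obtain $X'$. The inclusions $\Gamma(h')\subset\Gamma$ give (2) by spreading out. The general members of $h$ lift to $X'$, lie in fibres, and join general pairs of points of a fibre. This gives (1).
\end{proof}

\begin{theorem}\label{vertical}
Let $\rho:X'\to Y$ be as in Proposition \ref{quotient}. Suppose that $x\sim_ny$ in $X'(K)$ and that $\rho(x):\Spec K\to Y$ is dominant. Then $\rho(x)=\rho(y)$, and $x\sim_ny$ in the generic fibre of $\rho$.
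\end{theorem}

\begin{proof}
We argue by induction on $n$, for all $K$ at once. The case $n=0$ is clear. Let $(f,(a_P))$ be an $n$-ghost homotopy with endpoint $a_0(0)=x$. Then $\rho(a_0)$ is dominant. By induction $\rho(f)=\rho(a_0)$, and then $\rho(a_P)=\rho(f)$ for every $P$. So $c=\rho\circ f$ is a dominant morphism $\A^1_K\to Y$. If $c$ is constant, the induction hypothesis shows that $(f,(a_P))$ is a ghost homotopy in the generic fibre, and Lemma \ref{ghost} finishes the proof.

Suppose that $c$ is not constant. In $X'\times_Y\A^1_{\bar K}$ take the closure of the generic fibre over $\A^1_{\bar K}$, resolve its singularities, and let $\cX$ be the locus where the resolution is smooth over $\A^1_{\bar K}$. The $a_P$ give formal sections at all closed points. These lift to the resolution by properness, and a section passes through the smooth locus. So $\cX\to\A^1_{\bar K}$ is surjective, and Proposition \ref{horizontal} applies. As $\cX\to X'$ is dominant, the generic member of the resulting family is a dominant $\A^1$-curve in $X'$ which $\rho$ does not contract. This contradicts Proposition \ref{quotient}(2).
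\end{proof}

\section{$\A^1$-connected components of log rationally connected varieties}\label{patching}

We now prove Theorem \ref{main1}. Until the final proof, $X$ is a smooth \emph{affine} log rationally connected variety, embedded in an affine space. We proceed as follows.
\begin{itemize}
\item[(i)] We single out a class of good rational curves and show that one endpoint of such a curve can be moved freely.
\item[(ii)] We patch curves of this class into the poles of an arbitrary rational curve.
\item[(iii)] We deduce by induction that, over a large field, one such curve can replace any chain of ghost homotopies.
\end{itemize}
The method combines the smoothing of combs \cite{Ko2} with formal patching \cite{HH}. For proper varieties, a related use of local $R$-equivalences is due to Roth and Starr \cite{RS}. Here we must also control the poles of the new curve.

\subsection{Removable poles}

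\begin{notation}
We write $\pi=\pi_P\in K(t)$ for a uniformizer at $P$. We fix a family $h:M\times\A^1\to X$ over $k$, with $M$ affine but not necessarily connected, such that:
\begin{enumerate}
\item[(M1)] $(h,pr_2)$ is smooth, and $h$ includes the family of constant curves;
\item[(M2)] at each geometric point $x$, the vectors $\partial_sh(m,0)$ with $h(m,0)=x$ span $T_xX$;
\item[(M3)] for algebraically closed $\Omega\supset\bar k$, each point of $X(\Omega)$ is $h(m,1)$ for some $m\in M(\Omega)$ with $h(m,0)\in X(\bar k)$.
\end{enumerate}
To obtain it, use Corollary \ref{everypoint} to choose finitely many very free families whose maps $h_0$ cover $X_{\bar k}$. They are defined over a finite extension of $k$, and we regard their bases as $k$-schemes. Add the constant curves and the reversed families $h(m,1-s)$. Property (M3) holds because the smooth map $(h_0,h_1)$ of a very free family has open image and $X(\bar k)$ is dense in $X_\Omega$.
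\end{notation}

\begin{definition}
Let $\cO\supset k$ be a complete discrete valuation ring with fraction field $E$. A point of $X(E)$ is \emph{removable} if it equals $h(m,s)$ with $m\in M(E)$, $s\in E$ and $h(m,0)\in X(\cO)$. A curve $f\in X(K(t))$ is \emph{$h$-good} if it is removable in $X(K_P)$ for all closed points $P\in\PP^1_K$. We write $x\approx y$ if an $h$-good curve joins $x$ and $y$.
\end{definition}

Points of $X(\cO)$ are removable, and removability is preserved by extensions of discrete valuation rings. The relation $\approx$ is reflexive and symmetric. An $h$-good curve is good, and the points joined by a good curve are endpoints of a $1$-ghost homotopy. So $x\approx y$ implies $x\sim_2y$.

A ghost homotopy carries no information at $\infty$. The next lemma makes up for this.

\begin{lemma}\label{infinity}
For any $f\in X(K(t))$ there is $g\in K(t)$ with $g(0)=0$ and $g(1)=1$ such that $f\circ g$ is removable at the poles of $g$. In particular, $\A^1$-homotopic points are related by $\approx$.
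\end{lemma}

\begin{proof}
By (M3), $f$ becomes removable over a finite extension of $K((1/t))$. We may take this to be $K_1((t^{-1/e}))$, where $K_1=K[t]/(q)$ with $q$ irreducible and $q(0)q(1)\neq0$. Put $g=(q(1)t/q(t))^e$. Its only pole is the point $q=0$, and the completion there contains $K_1$ and an $e$-th root of $g$. This proves the first assertion. If $f$ is an $\A^1$-curve, then $f\circ g$ has no other poles, so it is $h$-good.
\end{proof}

\begin{definition}
Let $A$ be a $k$-algebra, and let $\Sigma\subset\PP^1_A$ be a closed subscheme, finite \'etale over $A$. A morphism $H:\PP^1_A\setminus\Sigma\to X$ is a \emph{good family over $A$} if there are
\begin{itemize}
\item an \'etale morphism $V\to\PP^1_A$ of finite presentation which is an isomorphism over $\Sigma$, and
\item morphisms $b:V\to X$ and $(m,s):V\setminus\Sigma\to M\times\A^1$,
\end{itemize}
such that $H=h(m,s)$ and $b=h(m,0)$ on $V\setminus\Sigma$.
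\end{definition}

These data are of finite presentation and stable under base change.

\begin{lemma}\label{families}
\leavevmode
\begin{enumerate}
\item Let $H$ be a good family. If the generic point of a morphism $\Spec\cO\to\PP^1_A$ is not in $\Sigma$, then its image under $H$ is removable.
\item Let $A=K[[\xi]]$ be a power series ring in $r\geq0$ variables, let $\Sigma\subset\PP^1_K$ be finite, and let $H:(\PP^1\setminus\Sigma)_A\to X$. Suppose that for each $P\in\Sigma$ we have $H=h(m,s)$ over $\cO_P[[\xi]][1/\pi]$, with $h(m,0)\in X(\cO_P[[\xi]])$. Then $H$ is a good family.
\item If $K$ is large, $x,y\in X(K)$, and $x\approx y$ over $K((\eps))$, then $x\approx y$ over $K$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), the morphism either avoids $\Sigma$ or lifts to $V$. For (2), note that $\cO_P[[\xi]]$ is the completed local ring of $\PP^1_A$ at $P$. Clear denominators and apply approximation to the henselization of this local ring. This gives $m$, $s$ and $b$ on an \'etale neighbourhood of $P$. Since $P_A$ is henselian, we can shrink this neighbourhood so that the preimage of $\Sigma_A$ maps isomorphically to $P_A$. For (3), the curve is a good family over $K((\eps))$ by (2). It descends, with its endpoints, to a finitely generated $K$-subalgebra. Specialize at a $K$-point and use (1).
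\end{proof}

\subsection{Deformation and patching}

\begin{lemma}\label{formal}
Let $f\in X(K(t))$, and let $\Sigma\subset\PP^1_K$ be a non-empty finite set containing its poles. Let $\xi$ be a finite set of variables. For $P\in\Sigma$, let $\Phi_P\in X(K_P[[\xi,w]])$, where $w$ is a finite set of variables depending on $P$. Assume that $\Phi_P(0,0)=f$ and that $\partial_w\Phi_P(0,0)$ is surjective.

Then there are a finite set $\Sigma'$ disjoint from $\Sigma$ and, with $U=\PP^1_K\setminus(\Sigma\cup\Sigma')$, a point $\tilde f\in X(\cO(U)[[\xi]])$ such that:
\begin{enumerate}
\item for $P\in\Sigma$, we have $\tilde f=\Phi_P(\xi,w_P)$, where the entries of $w_P$ lie in $(\xi)\cO_P[[\xi]]$;
\item for $P\in\Sigma'$, we have $\tilde f=h(m_P,s_P/\pi)$ with $m_P\in M(\cO_P[[\xi]])$ and $s_P\in\cO_P[[\xi]]$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\cE$ be the vector bundle on $\PP^1_K$ which equals $f^*T_X$ off $\Sigma$, and whose completed stalk at $P\in\Sigma$ is the lattice spanned by the partial derivatives $\partial_{w_i}\Phi_P(0,0)$. We first enlarge $\Sigma$ so as to kill $H^1(\cE)$.

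If $H^1(\cE)\neq0$, choose $0\neq\theta\in H^0(\cE^\vee\otimes\omega)$. The pairs $(t,m)$ with
\[
t\in\A^1\setminus\Sigma,\qquad h(m,0)=f(t),\qquad\langle\theta(t),\partial_sh(m,0)\rangle\neq0
\]
form a scheme smooth over $\A^1_K$, which is non-empty by (M2).

This scheme has a $K(P)$-point over some closed point $P$. To see this, take a curve in it dominating $\A^1$. It is birational over $\A^1$ to a curve $G(t,y)=0$ with $G$ monic in $y$, so it suffices to find infinitely many $P$ for which $G$ has a root in $K(P)$. We may assume that $c=G(t,0)\neq0$. For any $q\in K[t]$ of large degree, $G(t,cq)/c$ is a non-constant polynomial congruent to $1$ modulo $q$. Its prime factors give such points $P$ outside the zeros of $q$. (This is Schur's argument.)

Lift this $K(P)$-point to $m\in M(\cO_P)$ with $h(m,0)=f$. Let $m(w)\in M(\cO_P[[w]])$ be a formal coordinate system centred at $m$. Add $P$ to $\Sigma$, with $\Phi_P=h(m(w),w_0/\pi)$. The lattice at $P$ is enlarged by the vector $\pi^{-1}\partial_sh(m,0)$. So $\theta$ is no longer a section of $\cE^\vee\otimes\omega$, and $h^1(\cE)$ drops. After finitely many steps $H^1(\cE)=0$. Let $\Sigma'$ be the set of added points.

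We now solve $\tilde f=\Phi_P(\xi,w_P)$ modulo successive powers of $I=(\xi)$, starting with $f$ and $w_P=0$. Given a solution modulo $I^j$, lift $\tilde f$ and the $w_P$ arbitrarily; this is possible as $X$ is smooth and $U$ is affine. The discrepancy lies in $\bigoplus_P(f^*T_X\otimes K_P)\otimes I^j/I^{j+1}$. Since $H^1(\cE)=0$, the map
\[
H^0(U,f^*T_X)\oplus\bigoplus_P(\cE\otimes\cO_P)\longrightarrow\bigoplus_Pf^*T_X\otimes K_P
\]
is surjective. So the lifts can be corrected to a solution modulo $I^{j+1}$.
\end{proof}

We will use the following remark. Let $T$ be a smooth affine $K_P$-scheme and $\tau\in T(K_P)$. The inverse of a system of \'etale coordinates at $\tau$ is given by convergent power series $\tau(w)$. After replacing $w$ by $\pi^Nw$ for large $N$, their non-constant coefficients are integral, so $\tau(w)\in T(\cO_P[[w]][1/\pi])$. We call this a \emph{small chart} at $\tau$.

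\begin{proposition}\label{move}
Suppose that $x\approx y$ in $X(K)$. Then there are an affine \'etale neighbourhood $(\Lambda,o)\to(X_K,x)$ with $o\in\Lambda(K)$, a finite set $\Sigma\subset\PP^1_K\setminus\{0,\infty\}$, and a good family $H:\Lambda\times_K(\PP^1_K\setminus\Sigma)\to X$ such that $H(\cdot,0)$ is the given map to $X$ and $H(\cdot,\infty)=y$.
\end{proposition}

\begin{proof}
Let $f$ be $h$-good with $f(0)=x$ and $f(\infty)=y$. At a pole $P$ write $f=h(m,s)$ as in the definition of a removable point. Take a small chart $m(w)$ at $m$, so small that $h(m(w),0)\in X(\cO_P[[w]])$, and put $\Phi_P=h(m(w),s)$. Its derivative is surjective by (M1). In \'etale coordinates at $x$ and at $y$ respectively, put
\[
\Phi_0=f+\xi+tw,\qquad\Phi_\infty=f+t^{-1}w,
\]
where $K[[\xi]]$ is the completed local ring of $X_K$ at $x$.

Lemma \ref{formal} gives $\tilde f$. The coefficients of its coordinates are rational functions with poles bounded by one divisor, supported away from $0$ and $\infty$. They lie in a finite-dimensional space. So $\tilde f$ is a morphism $(\PP^1\setminus\Sigma)_{K[[\xi]]}\to X$, where $\Sigma$ consists of the poles of $f$ and the added points. Its value at $0$ is the tautological point and its value at $\infty$ is $y$. By Lemma \ref{families}(2) it is a good family.

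This family descends, with these two values, to a finitely generated subalgebra of $K[[\xi]]$ over the henselization of $X_K$ at $x$. By approximation, that subalgebra retracts onto the henselization. Pull back and descend to an \'etale neighbourhood.
\end{proof}

\begin{proposition}\label{patch}
Let $K$ be large and $f\in X(K(t))$. Let $\Sigma\subset\PP^1_K$ be a finite set containing $0$, $1$ and the poles of $f$. For $P\in\Sigma$, let $a_P\in X(\cO_P)$ satisfy $f\approx a_P$ over $K_P$. Then $a_0(0)\approx a_1(1)$.
\end{proposition}

\begin{proof}
For each $P\in\Sigma$, apply Proposition \ref{move} to $f\approx a_P$ over $K_P$. We obtain $\Lambda$, $o$ and a good family $H$ with $H(\cdot,\infty)=a_P$. In coordinates,
\begin{equation}\label{expansion}
H(\lambda,s)=a_P+\frac{\sum_{j<\deg q}\varphi_j(\lambda)s^j}{q(s)},
\end{equation}
where $q\in K_P[s]$ is monic, $q(0)\neq0$, the zeros of $q$ are the points removed from $\PP^1$, and the entries of the $\varphi_j$ are regular on $\Lambda$. Let $\lambda(w)$ be a small chart at $o$, and choose $C$ with $\pi^C\varphi_j(\lambda(w))$ integral for all $j$. Choose $L>C$ so large that $\pi^L\zeta$ has positive valuation for every root $\zeta$ of $q$. Put
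\[
\sigma=\eps\pi^{-L},\qquad\Phi_P(\eps,w)=H(\lambda(w),\sigma).
\]
Since $H(\cdot,0)$ is \'etale, Lemma \ref{formal} applies with $\xi=\eps$. It gives $\Sigma'$ and $\tilde f$.

\medskip\noindent\textbf{Claim 1:} $\tilde f\in X(K'(t))$, where $K'=K((\eps))$.

Put $A_P=\cO_P[[\eps]]$. For $P\in\Sigma\cup\Sigma'$, the coordinates of $\tilde f$ lie in $g_P^{-1}A_P$ for some $g_P\in A_P$ not divisible by $\eps$. Indeed, we can take a power of $\pi$, multiplied by $q(\sigma)$ if $P\in\Sigma$. By Weierstrass preparation, $A_P/(g_P)$ is finite and flat over $K[[\eps]]$. So the $g_P$ define a relative effective Cartier divisor $\mathcal D$ on $\PP^1_{K[[\eps]]}$. The coordinates of $\tilde f$ give compatible sections of $\cO(\mathcal D)$ modulo all powers of $\eps$. By the theorem on formal functions they are sections of $\cO(\mathcal D)$. This proves Claim 1.

\medskip\noindent\textbf{Claim 2:} $\tilde f$ is $h$-good over $K'$ and joins $a_0(0)$ and $a_1(1)$.

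Let $Q$ be a closed point of $\PP^1_{K'}$, specializing to $P\in\PP^1_K$. If $P\notin\Sigma\cup\Sigma'$, then $\tilde f$ is regular at $Q$. Otherwise we use the natural injection $A_P\to\cO_Q$. There are three cases.

If $P\in\Sigma'$, then $\tilde f$ is removable at $Q$ by Lemma \ref{formal}(2).

If $P\in\Sigma$ and $Q\neq P_{K'}$, then $\pi$ is a unit in $\cO_Q$. So $(\lambda(w_P),\sigma)$ is an $\cO_Q$-point of $\Lambda\times\PP^1$ with $q(\sigma)\neq0$, and Lemma \ref{families}(1) shows that $\tilde f$ is removable.

If $P\in\Sigma$ and $Q=P_{K'}$, then $\eps$ is a unit, $\sigma$ has valuation $-L$, and $q(\sigma)$ has valuation $-L\deg q$. By \eqref{expansion}, $\tilde f-a_P$ has valuation at least $L-C>0$. So $\tilde f$ is regular at $Q$ with value $a_P(P)$.

This proves Claim 2, and Lemma \ref{families}(3) completes the proof.
\end{proof}

\subsection{Stabilization}

\begin{theorem}\label{large}
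If $K$ is large and $x\sim_ny$ in $X(K)$ for some $n$, then $x\approx y$.
\end{theorem}

\begin{proof}
First, $\approx$ is transitive over $K$. If $x\approx y\approx z$, apply Proposition \ref{patch} to the constants $f=y$, $a_0=x$ and $a_1=z$.

We now use induction on $n$, for all large fields at once. By Lemma \ref{ghost} and transitivity, it suffices to treat the endpoints of an $n$-ghost homotopy $(f,(a_P))$, assuming the result for $\sim_n$. The fields $K_P$ are large, so $f\approx a_P$ for all $P\in\A^1_K$. Pull everything back along the function $g$ of Lemma \ref{infinity}. This does not change the endpoints. At a pole of $g$, the point $f\circ g$ is removable, so by the same lemma it is related by $\approx$ to an integral point. Thus Proposition \ref{patch} applies to $f\circ g$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
Let $X$ now be any smooth log rationally connected variety. Let $X'\to X$ be an affine torsor under a vector bundle.

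For (1), suppose that $x\sim_ny$. By Lemma \ref{modify} and Theorem \ref{large}, lifts of $x$ and $y$ to $X'$ are joined by a good curve over any large extension of $K$, in particular over $K((\eps))$. Its image in $X$ is good. If $K$ is large, it follows that $x\sim_2y$. Conversely, if a good curve over $K((\eps))$ joins $x$ and $y$, then $x\sim_2y$ over $K((t))$. So $f=y$, $a_0=x$ and $a_P=y$ for $P\neq0$ form a $2$-ghost homotopy, and $x\sim_3y$. This proves (1). It also shows that the maps in (2) are bijective on all fields.

For (2), let $R$ be a henselian local ring of a smooth $k$-scheme, with residue field $\kappa$. Choose a $k$-algebra section $\kappa\to R$. Let $\mathcal G$ be one of $\cS^3(X)$, $\cL(X)$ and $\pz(X)$. It suffices to show that $\mathcal G(\kappa)\to\mathcal G(R)$ is bijective. It is split injective, and $X'(R)\to\mathcal G(R)$ is surjective. So we must show that $a\in X'(R)$ and its reduction $\bar a\in X'(\kappa)$ have the same image in $\mathcal G(R)$.

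Apply Proposition \ref{move} to $\bar a\approx\bar a$. The point $a$ lifts to $\Lambda(R)$. After a change of coordinate on $\PP^1$, we obtain a good family $H$ over $R$ with $H(0)=a$ and $H(1)=\bar a$. Over $\A^1_R$, the complement of $\Sigma$ and the scheme $V$ form an elementary Nisnevich cover. The maps $H$ and $b$ are $\A^1$-homotopic on the overlap. Hence they glue to a section of $\cS(X')$ over $\A^1_R$, and $a=\bar a$ in $\cS^2(X')(R)$. Elementary Nisnevich squares are homotopy pushouts \cite[\S3.1]{MV}. So, after spreading out $R$, the maps also glue in $\mathcal H(k)$, and $a=\bar a$ in $\pz(X')(R)$.
\end{proof}

\section{Iterations of $\cS$ on arbitrary smooth varieties}

\begin{proof}[Proof of Theorem \ref{main3}(1)]
Let $\rho:X'\to Y$ be as in Proposition \ref{quotient}. Lift $x$ and $y$ to $X'$. The lift of $x$ is dominant, and by Lemma \ref{modify} the lifts are related by some $\sim_n$. By Theorem \ref{vertical}, this relation holds in the generic fibre of $\rho$, which is smooth and log rationally connected. Now apply Theorem \ref{main1} and Corollary \ref{everypoint} to that fibre.
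\end{proof}

For the counterexample we build a scheme of finite type containing infinitely many copies of $\Gm$, arranged so that contracting one copy causes the next to be contracted one iteration later.

\begin{construction}
Let $O=\Gm^3$ over $\mathbb Q$, with coordinates $(b,x,y)$. Let $E=E_1\sqcup\Gm$, where $E_1\subset O$ is the open set $y\neq1$. Define $d_0,d_1:E\to O$ by
\begin{align*}
d_0(b,x,y)&=(b,x,y),&d_1(b,x,y)&=(b/2,y,1)&&\text{on }E_1,\\
d_0(x)&=(1,x,1),&d_1(x)&=(1,1,1)&&\text{on }\Gm.
\end{align*}
Choose a closed embedding $\iota:E\to\A^N$. Then $(e,i)\mapsto(d_i(e),\iota(e),i)$ is a closed embedding of $E\times\{0,1\}$ in $O\times\A^{N+1}$. Let $Z$ be the union of $O\times\A^{N+1}$ and $E\times\A^1$ along $E\times\{0,1\}$. It is affine and of finite type.

For a field $K$, define $c:O(K)\to K^*\times K^*$ by
\[
c(b,x,1)=(b,x),\qquad c(b,x,y)=(b/2,y)\quad\text{if }y\neq1.
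\]
Put $C_n=\{1,2,4,\dots,2^{n-1}\}\times K^*$.
\end{construction}

\begin{proposition}\label{counter}
For $n\geq1$, the map $c$ identifies $Z(K)/{\sim_n}$ with the set obtained from $K^*\times K^*$ by collapsing $C_n$ to a point.
\end{proposition}

\begin{proof}
A point of $Z$ with values in a domain lies in one of the two closed pieces. So it is connected to a point of $O=O\times\{0\}$ by a chain of $\A^1$-homotopies. The schemes $O$ and $E$ contain no non-constant $\A^1$-curve. Hence $Z(K)/{\sim_1}$ is the coequalizer of $d_0,d_1:E(K)\to O(K)$. This is the case $n=1$.

Assume the result for $n$ and all fields, and let $(f,(a_P))$ be an $n$-ghost homotopy. We may suppose that $f$ and the $a_P$ lie in $O$. Let $a=(b,x,y)\in O(\cO_P)$, with reduction $\bar a$. Then $c(a)$ is a pair of units. Its reduction is $c(\bar a)$, except when $y\neq1$ and $\bar y=1$. In that case $c(a)=(b/2,y)$ and $c(\bar a)=(\bar b,\bar x)$.

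If $c(f)\in C_n$, then $c(a_P)\in C_n$ for all $P$, and so both endpoints map to $C_{n+1}$. If $c(f)\notin C_n$, then $c(f)=c(a_P)$ for all $P$. So $c(f)$ is a pair of units of $K[t]$, that is, of constants. The exceptional case cannot then occur, and both endpoints map to $c(f)$.

Conversely, let $x\in K^*$. Take $f=(1,1,1)$, $a_0=(2^n,x,1+t)$, and $a_P=f$ for $P\neq0$. Since $c(a_0)=(2^{n-1},1+t)\in C_n$, this is an $n$-ghost homotopy. Its endpoints map to $(2^n,x)$ and $(1,1)$. By Lemma \ref{ghost}, the result holds for $n+1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main3}(2)]
We use a variant of the embedding argument of \cite[Lemma 4.4]{BHS} and \cite{Gu}. Let $Z$ be defined in an affine space by $g_1=\dots=g_r=0$, and let $X$ be the complement of the hypersurface $\prod(1+g_i)=0$. Then $Z$ is a fibre of $\theta=(1+g_i)_i:X\to\Gm^r$. Since $\Gm^r$ is $\A^1$-invariant, $\theta$ factors through every $\cS^n(X)$. So $\theta$ is constant on any ghost homotopy. By Lemma \ref{ghost} and induction, the $\sim_n$-class in $X(K)$ of a point of $Z(K)$ is its $\sim_n$-class in $Z(K)$. By Proposition \ref{counter}, the points $(1,1,1)$ and $(2^n,1,1)$ agree in $\cS^{n+1}(X)(K)$ but not in $\cS^n(X)(K)$.
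\end{proof}

\section{Characterization of $\A^1$-connected varieties}

\begin{proof}[Proof of Theorem \ref{main2}]
For (1), we may replace $X$ by the variety $X'$ of Proposition \ref{quotient}, by Lemma \ref{modify}. Assume (a), and let $\Omega$ be an algebraic closure of $k(X\times X)$. The two tautological points of $X(\Omega)$ are related by some $\sim_n$. By Theorem \ref{vertical} they have the same image under $\rho$. So $Y$ is a point, and (b) follows from Proposition \ref{quotient}(1). Corollary \ref{everypoint} shows that (b) implies (c), and (c) clearly implies (a).

For (2), each of the two conditions implies (a). Hence $X$ is log rationally connected, and $\pz(X)\cong\cS^3(X)$ by Theorem \ref{main1}.
\end{proof}

\begin{examples}
We close with some consequences and limits of the theorems.
\begin{enumerate}
\item Let $X$ be a smooth $\A^1$-connected variety of any dimension, for instance an $\A^1$-contractible one. Let $(\bar X,D)$ be a simple normal crossings compactification. Log rationally connected varieties satisfy
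\[
H^0\big(\bar X,\Omega^1_{\bar X}(\log D)^{\otimes m}\big)=0\qquad\text{for all }m\geq1
\]
by \cite[\S2]{CZ}, so Theorem \ref{main2} gives this vanishing for $X$. If $k=\C$, condition (c) shows that the Kobayashi pseudodistance of $X$ is identically zero.

\item By \cite{CZ}, the complement of a smooth ample rationally connected divisor of dimension at least $2$ in a smooth projective variety is log rationally connected. So Theorem \ref{main1} applies to every hypersurface of degree less than $n$ in $\A^n_k$, $n\geq4$, whose projective closure and hyperplane section at infinity are smooth.

\item Smoothness is needed in Theorem \ref{main2}(2). The singular varieties $X_n$ of \cite{Gu} are $\A^1$-connected, and $\cS^n(X_n)\neq*$.
\end{enumerate}
\end{examples}

\end{document}
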